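\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bxi}{\boldsymbol{\xi}}

\title{Rigidity of regular graphs at the Maxwell threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

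\begin{document}

\begin{abstract}
A large regular graph cannot be rigid in $\R^d$ unless its degree is at least
$2d$. We prove the conjecture that, for every $d\ge2$, a random regular graph
of this degree is rigid with probability tending to one. It is even globally
rigid. The proof combines the recovery of a displacement from its projected
differences with a count of stresses over a finite field. We also construct
$2d$-regular graphs, and minimally rigid graphs of maximum degree $2d$, that
satisfy a Poincar\'e-Korn inequality with a constant independent of their size.
This disproves the conjecture that there are no $2d$-regular rigidity
expanders.
\end{abstract}

\maketitle

\section{Introduction}

\noindent We consider the equilibrium equations of a finite network of springs,
\begin{equation}\label{eq:system}
\mathbb{L}\bu=\mathbf{f}\quad\text{on }V,\qquad
\mathbb{L}\bu(x)=\sum_{y:\,xy\in E}(\be_{xy}\otimes\be_{xy})(\bu(x)-\bu(y)).
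\end{equation}
Here $G=(V,E)$ is a graph on $n$ vertices, the vertex $x$ sits at
$\bp(x)\in\R^d$, and $\be_{xy}$ is the unit vector in the direction of
$\bp(x)-\bp(y)$. The energy of a displacement $\bu:V\to\R^d$ is
\[
\cE(\bu)=\sum_{xy\in E}\cD(\bu)(x,y)^2,\qquad
\cD(\bu)(x,y)=(\bu(x)-\bu(y))\cdot\be_{xy}.
\]
It vanishes on the space $\cR$ of infinitesimal rigid motions
$\bz\mapsto A\bz+\mathbf b$, $A^{\intercal}=-A$, which has dimension
$D=\binom{d+1}{2}$. The graph is called $d$-rigid if, for generic positions,
these are the only displacements without energy. Equivalently,
\eqref{eq:system} is solvable for every load with zero total force and moment.

Maxwell's count shows that a $d$-rigid graph has at least $dn-D$ edges. A large
$k$-regular graph can therefore be $d$-rigid only if $k\ge2d$. We answer two
questions about the borderline degree $k=2d$, where only $D$ edges can be
spared. The first and main question is whether a typical graph of this degree
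is rigid. The second is whether a sequence of such graphs can satisfy the
Poincar\'e-Korn inequality
\begin{equation}\label{eq:PK}
c\,\min_{\br\in\cR}\sum_{x\in V}|\bu(x)-\br(\bp(x))|^2\le\cE(\bu)
\qquad\text{for all }\bu
\end{equation}
with $c>0$ independent of $n$. A sequence with this property is called a family
of rigidity expanders.

Our formulation follows the work of Kassmann, Mengesha and Scott \cite{KMS} on
the continuum version of \eqref{eq:system} that arises in peridynamics. They
obtain coercivity when the bonds fill only a narrow cone. The idea is that the
projected difference $\cD(\bu)$ records just one number per bond, but that
bonds in $d$ independent directions recover the whole displacement. A field
without strain is then rigid wherever it is tied to a few base points, and
rigidity spreads from there. For graphs the single step is the classical
Henneberg extension. We use this step, much as in \cite{KMS}, to pass from a dense set
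of vanishing projected differences to a rigid motion. We use its dual, that the
forces in any $d$ bonds at a vertex are determined by the other forces, to
produce this dense set.

We show that for every $d\ge2$ and $k\ge2d$ a random $k$-regular graph is
$d$-rigid with probability tending to one. For the conjecture, see
Krivelevich, Lew and Michaeli \cite{KLM1} and Lew, Nevo, Peled and Raz
\cite{LNPR3}. We also show that the graph is globally rigid, so that its edge
lengths determine a generic placement up to congruence.

Let us compare this with earlier work. The planar case is due to Jackson,
Servatius and Servatius \cite{JSS}, and rests on the combinatorial
characterization of rigidity in the plane. In higher dimensions, rigidity was
known for $k\ge d(d+1)$ by the connectivity theorem of Vill\'anyi \cite{Vil},
for $k\ge Cd\log d$ by \cite{KLM1}, and for $k\ge501d$ by \cite{KLM2}. The
closest result is that of Peled \cite{Peled}, who shows that the rigidity
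matrix has rank $\min\{k/2,d\}n+o(n)$. We remove the error term for $k\ge2d$.
The preprints \cite{KLM2,Peled} are quoted from memory and only for comparison;
no proof depends on them. We know of no earlier result that gives rigidity at
$k=2d$ in any dimension $d\ge3$.

The main step is to show that every nonzero stress involves almost all edges.
Counting kernel vectors over a finite field is the method of Huang \cite{Huang}
and M\'esz\'aros \cite{Mes} for adjacency matrices. The entropy functional that
governs our count appears in the work of Bowen \cite{Bowen} and of Backhausz
and Szegedy \cite{BS}. Passing through a dense rigidity closure and finishing
by expansion follows \cite{LNPR1}. A count with an exponential error is enough
for us, because a switching of two edges then yields the exact rank.

As for the second question, $k$-regular rigidity expanders were constructed in
\cite{LNPR3} for $k\ge2d+1$. Jord\'an and Tanigawa \cite{JT} conjectured for
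$d=2$ that none exist with $k=2d$, and the conjecture was extended to all $d$
in \cite{LNPR2,LNPR3}. We disprove it for every $d\ge2$. In fact \eqref{eq:PK}
can hold uniformly with exactly $dn-D$ edges and maximum degree $2d$. We use a
framework to carry out a linear computation, an idea that goes back to Kempe's
linkages and appears for stiffness matrices in \cite{KZ}.

The paper has two further sections. Section~\ref{sec:random} treats random
regular graphs, and Section~\ref{sec:PK} constructs the rigidity expanders.

\section{Rigidity of Random Regular Graphs}\label{sec:random}

\subsection{Notation and Definitions}
The dimension $d\ge2$ is fixed, and graphs are simple. A \emph{framework} is a
pair $(G,\bp)$ in which adjacent vertices have different positions. It is
\emph{generic} if the coordinates of $\bp$ are algebraically independent over
$\mathbb Q$. A \emph{flex} is a displacement with $\cE(\bu)=0$.

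The \emph{row} of a pair $xy$ is the linear form
$\bu\mapsto(\bu(x)-\bu(y))\cdot(\bp(x)-\bp(y))$. The rows of the edges make up
the rigidity matrix. For generic $\bp$ and $n\ge d$ its rank is at most $dn-D$,
with equality exactly when $G$ is $d$-rigid. A \emph{stress} is a linear
dependence among these rows, that is, a function $\omega$ on $E$ with
\begin{equation}\label{eq:stress}
\sum_{y:\,xy\in E}\omega_{xy}\,(\bp(y)-\bp(x))=0\qquad\text{for all }x\in V.
\end{equation}
Rows and stresses make sense for positions over any field.

\begin{definition}
Two distinct vertices $x,y$ are \emph{linked} in $G$ if, for generic $\bp$, the
row of $xy$ lies in the span of the rows of the edges. The graph is
\emph{globally $d$-rigid} if, for every generic $\bp$, each placement in $\R^d$
with the same edge lengths is congruent to $\bp$.
\end{definition}

Every flex of a generic framework satisfies $\cD(\bu)(x,y)=0$ on linked pairs.
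The following elementary lemma is the finite form of the argument by which
rigid motions are characterized in \cite[Section 2]{KMS}.

\begin{lemma}\label{lem:basic}
\begin{itemize}
\item[i)] Let $\bz_i$ be $d$ or $d+1$ affinely independent points, and suppose
that $(\bu_i-\bu_j)\cdot(\bz_i-\bz_j)=0$ for all $i,j$. Then exactly one
$\br\in\cR$ satisfies $\br(\bz_i)=\bu_i$ for all $i$.
\item[ii)] Let $\br\in\cR$, and let $\bz-\bz_1,\dots,\bz-\bz_d$ be a basis of
$\R^d$. If $(\mathbf w-\br(\bz_i))\cdot(\bz-\bz_i)=0$ for all $i$, then
$\mathbf w=\br(\bz)$.
\end{itemize}
\end{lemma}

\begin{proof}
In i) we may assume $\bz_1=\bu_1=0$. Then $\bu_i\cdot\bz_j=-\bu_j\cdot\bz_i$.
The linear map $\bz_i\mapsto\bu_i$ is defined on a subspace of codimension at
most one, so it has a unique skew-symmetric extension. In ii) we have
$(\br(\bz)-\br(\bz_i))\cdot(\bz-\bz_i)=0$, so $\mathbf w-\br(\bz)$ is
orthogonal to a basis.
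\end{proof}

\subsection{The main result}
Let $G_{n,k}$ be a uniformly random $k$-regular graph on $\{1,\dots,n\}$, where
$kn$ is even. We write a.a.s.\ for ``with probability tending to one as
$n\to\infty$''.

\begin{theorem}\label{thm:main}
Let $d\ge2$ and $k\ge2d$ be fixed. Then a.a.s.
\begin{itemize}
\item[i)] $G_{n,k}$ is $d$-rigid;
\item[ii)] $G_{n,k}$ is globally $d$-rigid;
\item[iii)] the graph with $dn-D$ edges obtained by deleting $D$ uniformly
random edges from $G_{n,2d}$ is $d$-rigid.
\end{itemize}
\end{theorem}

\begin{remark}
By Maxwell's count, neither the degree $2d$ nor the number of edges in iii) can
be lowered. The assumption $d\ge2$ is also needed, since a random $2$-regular
graph is a.a.s.\ disconnected.
\end{remark}

We use four standard facts about $G_{n,2d}$; see \cite{Wor}, and \cite{Bol} for
(R3). The positive constants $\alpha$ and $\gamma$ depend only on $d$.
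\begin{itemize}
\item[(R1)] Give each vertex $2d$ half-edges and pair all half-edges uniformly
at random. The resulting multigraph is simple with probability bounded away
from zero, and conditioned on this event it is $G_{n,2d}$.
\item[(R2)] A.a.s.\ every nonempty $U\subset V$ with $|U|\le\alpha n$ spans
fewer than $3|U|/2$ edges. In particular, some vertex of $U$ has at most two
neighbors in $U$.
\item[(R3)] A.a.s.\ at least $\gamma\min\{|U|,n-|U|\}$ edges leave each
$U\subset V$.
\item[(R4)] If a property is preserved under adding edges and holds a.a.s.\ for
$G_{n,2d}$, then it holds a.a.s.\ for $G_{n,k}$, for each fixed $k>2d$.
\end{itemize}
Fact (R2) is a union bound: sets of size $s$ contribute at most
$(C\sqrt{s/n})^s$. Fact (R4) is a consequence of the contiguity theorems in
\cite[Section 4]{Wor}, and allows us to take $k=2d$ from now on.

\subsection{The support of a stress}
The aim of this subsection is the following result.

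\begin{proposition}\label{prop:support}
Let $\eta\in(0,1)$ and let $\bp$ be generic. Then a.a.s.\ every nonzero stress
of $(G_{n,2d},\bp)$ vanishes on at most $\eta dn$ edges.
\end{proposition}

Let $\F$ be a field of prime order. A \emph{star} is a tuple
$(X_0;(X_i,W_i)_{i=1}^{2d})$, with $X_i\in\F^d$ and $W_i\in\F$, such that any
$d$ of the $2d$ vectors $X_i-X_0$ form a basis and
\begin{equation}\label{eq:star}
\sum_{i=1}^{2d}W_i(X_i-X_0)=0.
\end{equation}
The set $\Sigma=\{i:W_i\ne0\}$ is then empty or has at least $d+1$ elements. We
call the star \emph{mixed} if $0<|\Sigma|<2d$. We write $X=(X_0,\dots,X_{2d})$,
$W=(W_1,\dots,W_{2d})$, and $H$ for Shannon entropy.

\begin{lemma}\label{lem:entropy}
Let $(X,W)$ be a random star whose law is invariant under permutations of the
pairs $(X_i,W_i)$. Suppose that $X_0$ and $X_1$ have the same law and that the
star is mixed with probability at least $\beta$. Then
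\[
H(X,W)-d\,H(X_0,X_1,W_1)\le\Big(d-\frac{\beta}{4d}\Big)\log|\F|+(2d+1)\log2.
\]
\end{lemma}

\begin{proof}
Put $L=\log|\F|$ and $\delta=(2d+1)dL-H(X)\ge0$. The left side is
$\Phi_1+\Phi_2$, where
\[
\Phi_1=H(X)-d\,H(X_0,X_1),\qquad
\Phi_2=H(W\mid X)-d\,H(W_1\mid X_0,X_1).
\]
Let $a=H(X_0)$ and $b=H(X_1\mid X_0)$. Then $b\le H(X_1)=a$, and hence
$H(X)\le a+2db\le(d+\frac12)(a+b)$. It follows that
\begin{equation}\label{eq:phi1}
\Phi_1\le\frac{H(X)}{2d+1}\le dL-\frac{\delta}{4d}.
\end{equation}

Next let $s$ be a nonempty set with $\pi_s=\PP(\Sigma=s)>0$, and let $H_s$ be
entropy under the law conditioned on $\Sigma=s$. By symmetry the number
$h_s=H_s(W_i\mid X_0,X_i)$ is the same for all $i\in s$. Given $X$, equation
\eqref{eq:star} determines any $d$ of the $W_i$ from the others. Thus
$H_s(W\mid X)\le(|s|-d)h_s$. Since $H(\Sigma)\le2d\log2$, we get
\[
H(W\mid X)\le2d\log2+\sum_{s\ne\emptyset}\pi_s(|s|-d)h_s.
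\]
On the other hand, conditioning on $\Sigma$ does not increase entropy, so
\[
2d\,H(W_1\mid X_0,X_1)\ge\sum_{i=1}^{2d}H(W_i\mid X_0,X_i,\Sigma)
=\sum_{s\ne\emptyset}\pi_s|s|h_s.
\]
With $T=\sum_{0<|s|<2d}\pi_sh_s$, these two estimates give
\begin{equation}\label{eq:phi2}
\Phi_2\le2d\log2-\sum_{s\ne\emptyset}\pi_s\Big(d-\frac{|s|}2\Big)h_s
\le2d\log2-\frac T2.
\end{equation}

It remains to show that $\delta$ and $T$ cannot both be small. Fix $i\in s$. On
the event $\Sigma=s$ we can solve \eqref{eq:star} for $X_i$, which is therefore
determined by the other $2d$ positions, by $W_i$, and by the $W_j$ with
$j\in s\setminus\{i\}$. Hence
\[
H_s(X)\le2d^2L+L+2d\,h_s=(2d+1)dL-(d-1)L+2d\,h_s.
\]
We insert this into $H(X)\le H(\Sigma)+H(X\mid\Sigma)$ for the sets with
$0<|s|<2d$, and use the trivial bound $(2d+1)dL$ for the others. Since
$d\ge2$, we obtain
\[
\delta+2dT\ge\beta L-2d\log2.
\]
Adding \eqref{eq:phi1} and \eqref{eq:phi2} now proves the lemma.
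\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:support}]
Set $\beta=\min\{\eta/2,\ \gamma\min\{\alpha,\eta/2\}/(2d)\}$. The field $\F$
will be chosen large, depending only on $d$ and $\eta$.

{\bf Step 1.} We begin with a first moment estimate in the pairing model.
Assign a star to each vertex. The $i$th half-edge of a vertex with star $(X,W)$
receives the label $a=(X_0,X_i,W_i)$. Its reverse $\bar a=(X_i,X_0,W_i)$ is
different from $a$. Let $N_\beta$ be the number of assignments that have at
least $\beta n$ mixed stars and in which paired half-edges carry reverse
labels.

Fix the empirical law $\nu$ of the $n$ stars. There are $n^{O(1)}$ choices for
$\nu$, because $\F$ is fixed. Let $(X,W)$ be drawn from $\nu$ with its indices
$1,\dots,2d$ permuted uniformly at random. By concavity of entropy, the number
of assignments with empirical law $\nu$ is at most $e^{nH(\nu)}\le e^{nH(X,W)}$.
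Each of them has
\[
n_a=2dn\,\PP\big((X_0,X_1,W_1)=a\big)
\]
half-edges with label $a$. A compatible pairing exists only if
$n_a=n_{\bar a}$ for all $a$. In that case $X_0$ and $X_1$ have the same law,
and the random pairing is compatible with probability
\[
\frac{\prod_{\{a,\bar a\}}n_a!}{(2dn-1)!!}
\le\frac{\prod_{\{a,\bar a\}}n_a!}{(dn)!}
\le n^{O(1)}\,2^{dn}\,e^{-dnH(X_0,X_1,W_1)}.
\]
The last step is the usual estimate for a multinomial coefficient; the
unordered pair $\{a,\bar a\}$ has entropy $H(X_0,X_1,W_1)-\log2$. By
Lemma~\ref{lem:entropy},
\begin{equation}\label{eq:moment}
\mathbb E N_\beta\le n^{O(1)}\Big(2^{3d+1}|\F|^{\,d-\beta/(4d)}\Big)^n.
\end{equation}

{\bf Step 2.} Let $G$ be any $2d$-regular graph. Call $\bq:V\to\F^d$
\emph{admissible} if every set consisting of a vertex and $d$ of its neighbors
is placed at $d+1$ affinely independent points. Each vertex belongs to at most
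$C_d=(2d+1)\binom{2d}{d}$ such sets. If we place the vertices one at a time,
each has to avoid at most $C_d$ proper affine subspaces. For $|\F|\ge2C_d$
there are therefore at least $(|\F|^d/2)^n$ admissible placements.

{\bf Step 3.} Suppose that $G$ has the properties in (R2) and (R3), and that
$(G,\bp)$ has a nonzero stress supported in a set $S$ of at most $(1-\eta)dn$
edges. The $|S|\times|S|$ minors of the rows of $S$ are integer polynomials in
the positions. They vanish at a generic point, hence identically. So for every
admissible $\bq$ there is a nonzero stress $\omega$ of $(G,\bq)$ over $\F$ that
is supported in $S$. The pair $(\bq,\omega)$ assigns a star to each vertex. We
claim that at least $\beta n$ of these stars are mixed.

Let $U$ be the set of endpoints of the edges where $\omega\ne0$. Every vertex
of $U$ has at least $d+1\ge3$ neighbors in $U$, so $|U|>\alpha n$ by (R2). If
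$|U|\le(1-\eta/2)n$, then at least $\gamma\min\{\alpha,\eta/2\}n$ edges leave
$U$. Their endpoints in $U$ are mixed, and the claim follows. Otherwise we note
that at most $|S|/d\le(1-\eta)n$ vertices have all their edges in $S$. Then at
least $\eta n/2$ vertices of $U$ are mixed, and the claim follows again.

Thus $N_\beta\ge(|\F|^d/2)^n$ for every pairing that produces such a graph. By
\eqref{eq:moment} and Markov's inequality, this has probability at most
\[
n^{O(1)}\big(2^{3d+2}|\F|^{-\beta/(4d)}\big)^n,
\]
which tends to zero if $\F$ is large enough. We conclude by (R1)--(R3).
\end{proof}

\subsection{From stresses to rigidity}
For use in the proof of global rigidity, we allow the removal of one vertex.

\begin{proposition}\label{prop:rigid}
Let $Z=\emptyset$, or let $d\ge3$ and $Z=\{1\}$. Then $G_{n,2d}-Z$ is a.a.s.\
$d$-rigid.
\end{proposition}

\begin{proof}
We fix one generic $\bp$ for all graphs on $\{1,\dots,n\}$. If $G$ is
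$2d$-regular, then $G-Z$ has $dn-2d|Z|$ edges and rank at most $d(n-|Z|)-D$.
Its stresses thus form a space of dimension at least $D-d|Z|\ge3$. Extended by
zero, they are stresses of $G$.

Let $G=G_{n,2d}$, and let $(x,x')$ and $(y,y')$ be independent uniformly random
oriented edges of $G$. Call the triple $(G,(x,x'),(y,y'))$ \emph{good} if
$xx'$ and $yy'$ are distinct edges of $G-Z$ and deleting both does not change
the span of the rows of $G-Z$. The triple is a.a.s.\ good. Indeed, choose a
nonzero stress $\omega$ of $G-Z$ before the edges are drawn. After drawing
$xx'$, choose a nonzero stress $\omega'$ of $G-Z$ with $\omega'_{xx'}=0$. By
Proposition~\ref{prop:support}, a.a.s.\ $\omega_{xx'}\ne0$ and
$\omega'_{yy'}\ne0$. The two stresses then express both rows through the
remaining ones.

Let $\mathcal T$ be the set of triples in which $x,x',y,y'$ are distinct
vertices outside $Z$ and neither $xy$ nor $x'y'$ is an edge. For each $G$ this
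excludes only $O(n)$ of the $(2dn)^2$ choices. Hence our random triple is
uniform on $\mathcal T$, up to an error $O(1/n)$ in total variation. The
switching
\[
(G,(x,x'),(y,y'))\mapsto(G',(x,y),(x',y')),\qquad G'=G-xx'-yy'+xy+x'y',
\]
is an involution of $\mathcal T$. So the switched triple is a.a.s.\ good as
well. When it is, the row of $xy$ lies in the span of the rows of
$G'-Z-xy-x'y'$, which is a subgraph of $G-Z$. Since $G$ is regular, the pair
$(x,y)$ is uniform on $V\times V$ and independent of $G$. We conclude that
a.a.s.\ all but $o(n^2)$ pairs of vertices are linked in $G-Z$.

Fix a graph with this property and with the property in (R2). By averaging over
$d$-tuples we find pairwise linked vertices $x_1,\dots,x_d$ such that all but
at most $\alpha n$ vertices are linked to each of them. Let $\bu$ be a flex of
$G-Z$. By Lemma~\ref{lem:basic} i) we may subtract a rigid motion so that $\bu$
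vanishes at $x_1,\dots,x_d$. By Lemma~\ref{lem:basic} ii) the set
$U=\{\bu\ne0\}$ then has at most $\alpha n$ elements. If $U$ were nonempty,
(R2) would give a vertex of $U$ with at least $2d-2-|Z|\ge d$ neighbors in
$G-Z$ at which $\bu$ vanishes. By Lemma~\ref{lem:basic} ii), $\bu$ would vanish
at that vertex too. Hence $\bu=0$.
\end{proof}

For global rigidity we quote a lemma of Tanigawa \cite{Tan}. Write $K(N(v))$
for the complete graph on the neighbors of $v$. \emph{If $v$ has degree at
least $d+1$ in $G$, the graph $G-v$ is $d$-rigid, and $G-v+K(N(v))$ is globally
$d$-rigid, then $G$ is globally $d$-rigid.} The last hypothesis holds whenever
$G+K(N(v))$ is globally $d$-rigid. To see this, note that two placements of
$G-v+K(N(v))$ with equal edge lengths differ on $N(v)$ by an isometry, which
can be used to place $v$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (R4) it suffices to consider $G=G_{n,2d}$. Part i) is
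Proposition~\ref{prop:rigid} with $Z=\emptyset$.

For iii), note that by i) the space of stresses a.a.s.\ has dimension $D$.
Delete the random edges one at a time. By Proposition~\ref{prop:support},
a.a.s.\ each of the $D$ deletions lowers this dimension by one, and so leaves
the rank unchanged.

Part ii) for $d=2$ is the theorem of \cite{JSS} that $G_{n,4}$ is a.a.s.\
globally rigid in the plane. Let $d\ge3$, and let $B$ be the set of vertices
$v$ for which $G-v$ is not $d$-rigid. By Proposition~\ref{prop:rigid}, symmetry
and Markov's inequality, a.a.s.\ $|B|=o(n)$. By (R3), the components of $G-B$
with at most $n/2$ vertices have total size at most $2d|B|/\gamma$. Hence $G-B$
has a component with $t\ge(1-\alpha)n$ vertices. List them as $v_1,\dots,v_t$
so that each $v_i$ with $i>1$ is adjacent to an earlier one.

Put $G_0=G$, and obtain $G_i$ from $G_{i-1}$ by joining all neighbors of $v_i$
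in $G_{i-1}$ to one another. By induction, $v_1,\dots,v_i$ and their neighbors
in $G$ form a clique in $G_i$. So $G_t$ contains a clique on $t$ vertices. By
(R2) the other vertices can be added to this clique one at a time, each with at
least $2d-2\ge d+1$ neighbors among those already present. A point is
determined by its distances to $d+1$ affinely independent points, so $G_t$ is
globally $d$-rigid. Finally, $G_{i-1}-v_i$ is $d$-rigid because it contains
$G-v_i$. Tanigawa's lemma, applied for $i=t,\dots,1$, shows that $G$ is
globally $d$-rigid.
\end{proof}

\section{Uniform Poincar\'e-Korn Inequalities}\label{sec:PK}

\subsection{Setup and main result}
We now ask how large the constant in \eqref{eq:PK} can be. Following
\cite{JT}, let $a_d(G)$ be the supremum over $\bp$ of the $(D+1)$st smallest
eigenvalue of $\mathbb L$. If \eqref{eq:PK} holds for some $\bp$, then
$a_d(G)\ge c$. Nonadjacent vertices will share positions in our construction.
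The eigenvalues depend continuously on $\bp$, so the positions can be made
generic afterwards.

\begin{theorem}\label{thm:PK}
For every $d\ge2$ there are $c_d>0$ and arbitrarily large graphs $G=(V,E)$ with
\[
|E|=d|V|-D,\qquad\text{maximum degree }2d,\qquad a_d(G)\ge c_d.
\]
Each of them is a spanning subgraph of a $2d$-regular graph $G^+$ with
$a_d(G^+)\ge c_d$.
\end{theorem}

We first build a finite framework that averages rigid motions. We then adjust
its degrees and connect many copies of it.

\subsection{A framework that averages rigid motions}
Fix affinely independent points $\bz_1,\dots,\bz_d$. A \emph{port} is a list of
$d$ vertices with these positions. Its displacement is an element of
$(\R^d)^d$. By Lemma~\ref{lem:basic} i) we may regard $\cR$ as a subspace of
$(\R^d)^d$.

\begin{lemma}\label{lem:average}
Let $m$ be a power of two. There are a linear projection $\Pi$ of $(\R^d)^d$
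onto $\cR$ and a framework $F$ with $m$ input ports and one output port, all
disjoint, such that
\begin{itemize}
\item[i)] $|E(F)|=d(|V(F)|-md)$;
\item[ii)] a flex with inputs $I_1,\dots,I_m$ has output
$\frac1m\sum_{i=1}^m\Pi I_i$;
\item[iii)] a flex whose inputs vanish is zero.
\end{itemize}
\end{lemma}

\begin{proof}
A \emph{body} is a complete graph on $d+1$ affinely independent points. Under a
flex it moves by a unique $\br\in\cR$. For $\bxi\ne0$ we call
$\ell_{\bz,\bxi}(\br)=\br(\bz)\cdot\bxi$ a \emph{line functional}. It does not
change when $\bz$ moves along the line $\bz+\R\bxi$. The functionals
$\ell_{\bz_j,\bxi}$ span the dual of $\cR$. We start from the input ports, with
no edges, and use two operations.

(A) Given a body and a point $\bz$, add a vertex at $\bz$ and join it to $d$
vertices of the body in linearly independent directions. By
Lemma~\ref{lem:basic} ii) its displacement is $\br(\bz)$.

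(B) Let $\ell_1,\dots,\ell_D$ be a basis of line functionals, with directions
$\bxi_i$, and let $y_i$ be an existing vertex on the line of $\ell_i$. Add a
new body. For each $i$, attach to it by (A) a vertex at another point of that
line, and join this vertex to $y_i$. The motion of the new body is determined
by $\ell_i(\br)=\bu(y_i)\cdot\bxi_i$.

Both operations add $d$ edges per new vertex, since $2D=d(d+1)$. In both, the
new displacements are linear functions of the old ones. So i) and iii) hold for
every framework built in this way.

Applying (B) to each input port, with one fixed basis chosen among the
$\ell_{\bz_j,\bxi}$, gives bodies with motions $\Pi I_i$. Here $\Pi$ is linear
and is the identity on $\cR$. Next, by (A) and (B) we can build a body that
takes the value of each functional in a basis from any existing body we like.
The same holds for any independent set of line functionals, which we may extend
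to a basis.

Let $\br_1,\br_2$ be the motions of two bodies. Let $\ell=\ell_{\bz,\bxi}$, and
choose $\ell'=\ell_{\bz,\bxi'}$ with $\bxi'$ not parallel to $\bxi$. Then
$\ell+\ell'$ and $\ell-\ell'$ are line functionals too. Build bodies with
motions $\br_3,\br_4$ such that
\begin{align*}
\ell(\br_3)&=\ell(\br_2),&\ell'(\br_3)&=\ell'(\br_1),\\
(\ell+\ell')(\br_4)&=(\ell+\ell')(\br_3),&
(\ell-\ell')(\br_4)&=(\ell-\ell')(\br_1).
\end{align*}
Then $2\ell(\br_4)=\ell(\br_1)+\ell(\br_2)$. We do this for each $\ell$ in a
basis and collect the resulting values in one more body. Its motion is
$\frac12(\br_1+\br_2)$. Iterating gives a body with motion
$\frac1m\sum\Pi I_i$, to which we attach the output port by (A).
\end{proof}

\begin{lemma}\label{lem:cell}
Let $M>m$. There is a framework $\mathcal C$ with $M$ input ports and $M$
output ports, all disjoint, such that
\begin{itemize}
\item[i)] port vertices have degree $d$ and all other vertices have degree
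$2d$; no two port vertices are adjacent, and no input vertex shares a neighbor
with an output vertex;
\item[ii)] for some constant $C$, every displacement $\bu$ with inputs $I_i$
and outputs $O_j$ satisfies
\begin{equation}\label{eq:cell}
\sum_{j=1}^M\Big|O_j-\frac1m\sum_{i=1}^m\Pi I_i\Big|^2\le C\cE(\bu),\qquad
\sum_{x}|\bu(x)|^2\le C\Big(\cE(\bu)+\sum_{i=1}^M|I_i|^2\Big).
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Let $n_0=|V(F)|$ and let $t$ be large. Fix a tree with $t$ inner vertices of
degree $d+1$ and $(d-1)t+2$ leaves. Replace each vertex $v$ of $F$ by
$(d-1)t+2$ \emph{twins} at $\bp(v)$. For each coordinate vector $\be_i$, add a
copy of the tree whose leaves are these twins and whose inner vertices, called
\emph{relays}, sit at $\bp(v)+j\be_i$, $1\le j\le t$. For a flex,
$\bu\cdot\be_i$ is constant on this tree. So all twins of $v$ have the same
displacement.

Attach the edges of $F$ to twins of their endpoints, using each twin at most
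once. From the unused twins form one copy of each input port of $F$ and $M$
copies of its output port. Add $M-m$ further input ports consisting of isolated
vertices, which we call \emph{idle}.

There are $N=dtn_0$ relays, and each needs $d-1$ more edges. For any other
vertex, call the edges it lacks to reach the degree in i) its
\emph{vacancies}. By Lemma~\ref{lem:average} i), the total number of vacancies
is
\[
dn_0\big((d-1)t+2\big)-2d(n_0-md)-d^2(m+M)+d^2(M-m)=(d-1)N.
\]

We move all vacancies to new \emph{auxiliary} vertices in general position.
Each will be joined to $d$ earlier vertices, so the total does not change.
First join $d$ auxiliary vertices to all vertices of one idle port. They have
$d^2$ vacancies. As long as a twin or an idle vertex has a vacancy, join a new
auxiliary vertex to it and to $d-1$ distinct auxiliary vertices with a vacancy.
This is always possible: the number of auxiliary vacancies grows by one at each
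step, and no vertex has more than $d$. At the end, list the $(d-1)N$ vacancies
vertex by vertex, and fill the $j$th by an edge to relay number $j$ modulo $N$.
Since $N\ge d$, each relay receives $d-1$ distinct auxiliary neighbors. This
gives i).

A flex of $\mathcal C$ induces a flex of $F$, so all its outputs equal
$\frac1m\sum_{i\le m}\Pi I_i$. If all its inputs vanish, it vanishes on the
twins by Lemma~\ref{lem:average} iii). By Lemma~\ref{lem:basic} ii) it then
vanishes on the auxiliary vertices, in the order of their creation. It also
vanishes on each relay, since $\be_i$ and the directions to the $d-1$ auxiliary
neighbors form a basis. Thus in each inequality of \eqref{eq:cell} the left
side vanishes whenever the right side does. Both sides are nonnegative
quadratic forms on a finite-dimensional space, and ii) follows.
\end{proof}

\subsection{Construction of the graphs}
Let $V_j=(\mathbb Z/2^j\mathbb Z)^2$, and let $\pi:V_j\to V_{j-1}$ be the
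reduction map, which is four-to-one. By the Margulis--Gabber--Galil theorem
\cite[Section 8]{HLW}, there are eight permutations of $V_j$ whose averaging
operator has norm at most $5\sqrt2/8$ on functions of mean zero. Taking its
twelfth power, we obtain $m=8^{12}$ permutations $\sigma_1,\dots,\sigma_m$ of
$V_j$ such that $Pf=\frac1m\sum_if\circ\sigma_i$ has norm at most $\frac14$ on
these functions. All norms are $\ell^2$ norms for counting measure.

\begin{lemma}\label{lem:hardy}
For $0\le j\le J$ let $f_j$ be a function on $V_j$ with values in a Euclidean
space and with mean $\mu_j$. Put $g_j=f_j-(Pf_{j-1})\circ\pi$. Then
\[
\sum_{j=0}^J\|f_j-\mu_J\|^2\le5\sum_{j=1}^J\|g_j\|^2.
\]
\end{lemma}

\begin{proof}
Let $a_j=\|f_j-\mu_j\|$ and $b_j=2^j|\mu_j-\mu_J|$. Composition with $\pi$
doubles norms, and $g_j$ has mean $\mu_j-\mu_{j-1}$. Hence
\[
a_j\le\tfrac12a_{j-1}+\|g_j\|,\qquad
b_{j-1}\le\tfrac12b_j+\tfrac12\|g_j\|,\qquad a_0=b_J=0.
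\]
Minkowski's inequality gives $\sum a_j^2\le4\sum\|g_j\|^2$ and
$\sum b_j^2\le\sum\|g_j\|^2$. The left side of the claim is
$\sum(a_j^2+b_j^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PK}]
Let $M=5m$. Take a copy $\mathcal C_v$ of $\mathcal C$ for each $v$ in the
disjoint union of $V_0,\dots,V_J$. We identify input ports with output ports,
using each port at most once.

For $v\in V_j$, $j\ge1$ and $i\le m$, the $i$th input of $\mathcal C_v$ is
identified with an output of $\mathcal C_{\sigma_i(\pi v)}$. For the only
element $o$ of $V_0$, the inputs $2,\dots,m$ of $\mathcal C_o$ are identified
with outputs of $\mathcal C_o$ itself. Its first input is called the
\emph{root}; we join the $d$ vertices of the root to one another. So far fewer
than $5m$ outputs of each copy have been used. We identify the idle inputs with
unused outputs in any way. Exactly one output port is left over.

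By Lemma~\ref{lem:cell} i) the resulting graph $G$ is simple. The root vertices
have degree $2d-1$, those of the leftover port have degree $d$, and all others
have degree $2d$. Hence $|E|=d|V|-D$. To obtain $G^+$, join the vertices of the
leftover port to one another, and join its $i$th vertex to root vertex $i+1$
modulo $d$. Adding edges does not decrease the energy, so it remains to prove
\eqref{eq:PK} for $G$. Below, $C$ depends only on $d$.

Let $\bu$ be a displacement of $G$, and let $I_i^v$ be its inputs on
$\mathcal C_v$. Define $f(v)=\frac1m\sum_{i\le m}\Pi I_i^v\in\cR$, and let
$f_j$ be the restriction of $f$ to $V_j$. By the first inequality in
\eqref{eq:cell}, the squared distance of each output of $\mathcal C_v$ from
$f(v)$ is at most $C$ times the energy in $\mathcal C_v$. The copies have no
edges in common, so our identifications give
\[
\sum_{j=1}^J\|f_j-(Pf_{j-1})\circ\pi\|^2\le C\cE(\bu).
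\]
Lemma~\ref{lem:hardy} yields $\br\in\cR$ with
$\sum_v|f(v)-\br|^2\le C\cE(\bu)$. Subtracting $\br\circ\bp$ from $\bu$
replaces $f$ by $f-\br$, so we may assume $\br=0$.

The first inequality in \eqref{eq:cell} now bounds the sum of $|\bu|^2$ over
all output ports by $C\cE(\bu)$. This covers every input port except the root.
For the root we have $\Pi I_1^o=mf(o)-\sum_{i=2}^m\Pi I_i^o$, so
$|\Pi I_1^o|^2\le C\cE(\bu)$. Moreover $|I_1^o-\Pi I_1^o|^2\le C\cE(\bu)$,
because by Lemma~\ref{lem:basic} i) the left side vanishes whenever the edges
within the root carry no energy. Summing the second inequality in
\eqref{eq:cell} over all copies gives $\sum_x|\bu(x)|^2\le C\cE(\bu)$. This is
\eqref{eq:PK} with a constant independent of $J$.
\end{proof}

\begin{remark}
Together with \cite{LNPR3}, Theorem~\ref{thm:PK} shows that for $d\ge2$ there
are $k$-regular rigidity expanders if and only if $k\ge2d$. Our arguments do
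not decide whether $a_d(G_{n,2d})$ stays bounded away from zero.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BS} \'A. Backhausz and B. Szegedy, \emph{On large-girth regular graphs
and random processes on trees}, Random Structures Algorithms 53 (2018).

\bibitem{Bol} B. Bollob\'as, \emph{The isoperimetric number of random regular
graphs}, European J. Combin. 9 (1988).

\bibitem{Bowen} L. Bowen, \emph{The ergodic theory of free group actions:
entropy and the $f$-invariant}, Groups Geom. Dyn. 4 (2010).

\bibitem{HLW} S. Hoory, N. Linial and A. Wigderson, \emph{Expander graphs and
their applications}, Bull. Amer. Math. Soc. 43 (2006).

\bibitem{Huang} J. Huang, \emph{Invertibility of adjacency matrices for random
$d$-regular graphs}, Duke Math. J. 170 (2021).

\bibitem{JSS} B. Jackson, B. Servatius and H. Servatius, \emph{The
2-dimensional rigidity of certain families of graphs}, J. Graph Theory 54
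(2007).

\bibitem{JT} T. Jord\'an and S. Tanigawa, \emph{Rigidity of random subgraphs
and eigenvalues of stiffness matrices}, SIAM J. Discrete Math. 36 (2022).

\bibitem{KMS} M. Kassmann, T. Mengesha and J. Scott, \emph{Solvability of
nonlocal systems related to peridynamics}, Commun. Pure Appl. Anal. 18 (2019).

\bibitem{KLM1} M. Krivelevich, A. Lew and P. Michaeli, \emph{Rigid partitions:
from high connectivity to random graphs}, J. Combin. Theory Ser. B (2025).

\bibitem{KLM2} M. Krivelevich, A. Lew and P. Michaeli, \emph{Combinatorial
sufficient conditions for graph rigidity and applications to random graphs},
preprint, 2026.

\bibitem{KZ} R. Kyng and P. Zhang, \emph{Hardness results for structured linear
systems}, Proceedings of FOCS 2017.

\bibitem{LNPR1} A. Lew, E. Nevo, Y. Peled and O. E. Raz, \emph{Sharp threshold
for rigidity of random graphs}, Bull. Lond. Math. Soc. 55 (2023).

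\bibitem{LNPR2} A. Lew, E. Nevo, Y. Peled and O. E. Raz, \emph{On the
$d$-dimensional algebraic connectivity of graphs}, Israel J. Math. 256 (2023).

\bibitem{LNPR3} A. Lew, E. Nevo, Y. Peled and O. E. Raz, \emph{Rigidity
expander graphs}, Combinatorica 45 (2025).

\bibitem{Mes} A. M\'esz\'aros, \emph{The distribution of sandpile groups of
random regular graphs}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{Peled} Y. Peled, \emph{On the $d$-rigidity phase transition in random
graphs}, preprint, 2026.

\bibitem{Tan} S. Tanigawa, \emph{Sufficient conditions for the global rigidity
of graphs}, J. Combin. Theory Ser. B 113 (2015).

\bibitem{Vil} S. Vill\'anyi, \emph{Every $d(d+1)$-connected graph is globally
rigid in $\R^d$}, J. Combin. Theory Ser. B (2025).

\bibitem{Wor} N. C. Wormald, \emph{Models of random regular graphs}, in Surveys
in Combinatorics 1999, London Math. Soc. Lecture Note Ser. 267, Cambridge
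University Press, 1999.

\end{thebibliography}

\end{document}
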